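\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PL}{\mathcal{P}_{\Lambda}}
\newcommand{\Real}{\operatorname{Re}}

\allowdisplaybreaks[3]

\begin{document}
\title[The Sidon exponent of a $p$-Rider set]
{The Sidon exponent of a $p$-Rider set\\ and the union problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a form of the resonance method for trigonometric polynomials whose coefficients have arbitrary signs. It shows that a $p$-Rider set, $1\le p<2$, is $q$-Sidon for every $q>p$. This was previously known for $p<4/3$ and $q>p/(2-p)$. It follows that the Sidon exponent of a union of two sets is the larger of their Sidon exponents, and that the Sidon exponent of a set is determined by the sizes of its quasi-independent subsets. For the set $\{2^m3^n\}$, the exponent is $4/3$.
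\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to extend three basic theorems on Sidon sets, due to Drury \cite{D}, Rider \cite{R}, and Pisier \cite{P2}, to $p$-Sidon sets, with an arbitrarily small loss in the exponent. All three extensions come from one lower bound for the uniform norm, and we state this bound first.

Let $G$ be a compact abelian group with normalized Haar measure. We write its dual group $\Gamma$ additively and denote by $e_a$ the character corresponding to $a$ in $\Gamma$. For $\Lambda\subset\Gamma$, let $\PL$ be the space of trigonometric polynomials $f=\sum_{a\in\Lambda}\widehat f(a)e_a$. The set $\Lambda$ is called respectively \emph{$p$-Sidon} and \emph{$p$-Rider} if there is a constant $C$ such that
\[ \|\widehat f\,\|_p\le C\|f\|_\infty \qquad\text{and}\qquad
\|\widehat f\,\|_p\le C\,\E\Big\|\sum_{a}\pm\widehat f(a)e_a\Big\|_\infty \]
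for all $f$ in $\PL$, where the signs are independent and uniformly distributed. Every $p$-Sidon set is $p$-Rider, and Rider's theorem is the converse for $p=1$.

\begin{theorem}\label{thm:rider}
Let $1\le p<2$. If $\Lambda$ is a $p$-Rider set, then $\Lambda$ is a $q$-Sidon set for every $q>p$.
\end{theorem}

No exponent below $p$ is possible, because Blei \cite{B2} constructed, for each $1<p<2$, a $p$-Sidon set that is not $q$-Sidon for any $q<p$. The problem of extending Rider's theorem to $p>1$ is recorded in \cite{LQR,LLQR,Ba}. The best earlier result is that of Lef\`evre and Rodr\'iguez-Piazza \cite{LR}, who obtained the conclusion of Theorem~\ref{thm:rider} when
\[ p<4/3 \qquad\text{and}\qquad q>p/(2-p). \]
For $p\ge 4/3$, it appears to have been unknown whether a $p$-Rider set must be $q$-Sidon for any $q<2$.

Our second theorem concerns the \emph{Sidon exponent}
\[ \sigma(\Lambda):=\inf\{q\in[1,2]:\ \Lambda \text{ is $q$-Sidon}\}. \]
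The study of $p$-Sidon sets began with Bo\.zejko and Pytlik \cite{BP}, Edwards and Ross \cite{ER}, and Johnson and Woodward \cite{JW}. The model example is a product of $\ell$ infinite Sidon sets, whose exponent is $2\ell/(\ell+1)$. Drury proved that the union of two $1$-Sidon sets is $1$-Sidon, and the \emph{union problem} asks for the corresponding statement when $p>1$; see \cite{LR,Ba}. Pisier's theorem describes $1$-Sidon sets in arithmetic terms. A set $B\subset\Gamma$ is \emph{quasi-independent} if distinct finite subsets of $B$ have distinct sums, and we let $d(A)$ be the largest size of a quasi-independent subset of a finite set $A$. Then $\Lambda$ is $1$-Sidon if and only if $d(A)\gg|A|$ for all finite subsets $A\ne\{0\}$ of $\Lambda$. For an infinite set $\Lambda$, we put
\[ \delta(\Lambda):=\liminf_{N\to\infty}\ \min_{A\subset\Lambda,\ |A|=N}\frac{\log d(A)}{\log N}. \]

\begin{theorem}\label{thm:union}
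For all infinite subsets $\Lambda$, $\Lambda_1$, $\Lambda_2$ of $\Gamma$, we have
\begin{align}
\label{eq:arith} \sigma(\Lambda)&=\frac{2}{1+\delta(\Lambda)},\\
\label{eq:union} \sigma(\Lambda_1\cup\Lambda_2)&=\max\big(\sigma(\Lambda_1),\sigma(\Lambda_2)\big).
\end{align}
\end{theorem}

These results apply to sets with no evident product structure, as the next two statements show.

\begin{corollary*}
\textup{(a)} The set of positive integers composed of $\ell\ge1$ given primes has Sidon exponent $2\ell/(\ell+1)$.

\textup{(b)} Let $\alpha\ge1$, and suppose that $\|f\|_s\le Cs^{\alpha/2}\|f\|_2$ for all $f$ in $\PL$ and all $s\ge2$. Then $\sigma(\Lambda)\le 2\alpha/(\alpha+1)$.
\end{corollary*}

Other thinness properties of the sets in (a), and in particular of $\{2^m3^n\}$, are studied in \cite{GV,FQQ}. Part (b) is a counterpart of Pisier's converse \cite{P1} to Rudin's inequality, which concerns $\alpha=1$.

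To see what has to be proved, suppose that $f$ has $N$ coefficients of modulus one, and set $\eps=2/p-1$. By a theorem of Rodr\'iguez-Piazza, recalled in Section~\ref{sec:moments}, the spectrum of $f$ contains about $N^{\eps}$ quasi-independent frequencies. Even if we could isolate them, they would only give $\|f\|_\infty\gg N^{\eps}$, which corresponds to the exponent $p/(2-p)$. Theorem~\ref{thm:rider} requires nearly $N^{(1+\eps)/2}$, so that all $N$ terms must be given a small bias in a common direction.

We produce this bias by testing $f$ against auxiliary polynomials, as in Soundararajan's resonance method \cite{So}. Like the long resonators of Aistleitner \cite{A} and of Bondarenko and Seip \cite{BS}, ours are restricted only by their number of terms; test functions of a similar kind occur in coding theory \cite{NS}. Long resonators normally require nonnegative coefficients, which allow unknown relations between the frequencies to be discarded. Here we cannot discard these relations. Instead, we take the frequencies of the resonator to be the positions of a random walk, and we let the phase at each position depend on the conditional law of one step, given that position. This law takes account of all the relations, and an entropy computation of the kind used by Kaimanovich and Vershik \cite{KV} shows that it changes little from one step to the next.

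Section~\ref{sec:moments} contains the moment estimates that we need, and the resonators are constructed in Section~\ref{sec:res}. We prove Theorem~\ref{thm:rider} in Section~\ref{sec:proof1} and deduce the other results in Section~\ref{sec:proof2}.

We stress that we do not decide the endpoint questions: whether a $p$-Rider set, or a union of two $p$-Sidon sets, is $p$-Sidon. Our argument loses a small power of $N$ through Lemma~\ref{lem:moments}. Even without that loss, logarithms would remain, since each step of the walk may carry entropy $\log N$.

\section{Moment estimates for $p$-Rider sets}\label{sec:moments}

We fix $1\le p<2$ and set $\eps:=2/p-1$, so that $0<\eps\le1$. The following theorem of Rodr\'iguez-Piazza \cite{RP} is the only result about thin sets that we will use. It can also be found in \cite[Theorem~4.3]{LLQR}, as the case of Gaussian variables.

\begin{lemma}\label{lem:RP}
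The following conditions on $\Lambda\subset\Gamma$ are equivalent.
\begin{itemize}
\item[(i)] $\Lambda$ is a $p$-Rider set.
\item[(ii)] There is a $c>0$ such that $d(A)\ge c|A|^{\eps}$ for every finite subset $A\neq\{0\}$ of $\Lambda$.
\item[(iii)] There is a $C_0\ge1$ such that, with $1/r_0=1-\eps/2$,
\begin{equation}\label{eq:R}
\|g\|_s\le C_0\sqrt{s}\,\|\widehat g\|_{r_0}\qquad (g\in\PL,\ s\ge2).
\end{equation}
\end{itemize}
\end{lemma}

Until the end of Section~\ref{sec:proof1}, $\Lambda$ is a $p$-Rider set. Since \eqref{eq:R} holds for $\Lambda\cup(-\Lambda)$ with $2C_0$ in place of $C_0$, we may assume that $\Lambda=-\Lambda$.

Our aim in this section is to replace $r_0$ by any exponent less than $2$. We write $H$ for Shannon entropy, with natural logarithms. We first translate \eqref{eq:R} into an entropy inequality, by the usual duality between such inequalities and bounds for multilinear forms (see \cite{CC}).

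\begin{lemma}\label{lem:entropy}
Let $b_1,\ldots,b_t$ be random variables, each taking finitely many values in $\Lambda$, and suppose that their sum is constant. Then
\[ H(b_1,\ldots,b_t)\le\Big(1-\frac{\eps}{2}\Big)\sum_{i=1}^tH(b_i)+t\log(C_0\sqrt t). \]
\end{lemma}

\begin{proof}
The case $t=1$ is trivial, so let $t\ge2$. Let $n$ be the value of the sum, $\pi$ the joint law, and $\pi_i$ the law of $b_i$. The polynomials $g_i:=\sum_a\pi_i(a)^{1/r_0}e_a$ satisfy $\|\widehat{g_i}\|_{r_0}=1$. By Jensen's inequality,
\[ H(b_1,\ldots,b_t)-\frac1{r_0}\sum_{i=1}^tH(b_i)
=\E\log\frac{\prod_i\pi_i(b_i)^{1/r_0}}{\pi(b_1,\ldots,b_t)}
\le\log\sum_{a_1+\cdots+a_t=n}\ \prod_{i=1}^t\widehat{g_i}(a_i). \]
The last sum is a Fourier coefficient of $g_1\cdots g_t$. By H\"older's inequality and \eqref{eq:R}, it is at most $\prod_i\|g_i\|_t\le(C_0\sqrt t)^t$.
\end{proof}

\begin{lemma}\label{lem:moments}
For every $1\le r<2$, there is a constant $C=C(C_0,\eps,r)$ such that
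\[ \|g\|_s\le Cs^{1/(2\eps)}\|\widehat g\|_r\qquad(g\in\PL,\ s\ge2). \]
\end{lemma}

\begin{proof}
Fix a nonempty finite set $A=-A\subset\Lambda$. For even $T$, we call a random element $(a_1,\ldots,a_T)$ of $A^T$ \emph{admissible} if its entries have sum $0$ and all of $\pm a_1,\ldots,\pm a_T$ have the same law. Set
\[ B(T):=\max\Big(\frac1TH(a_1,\ldots,a_T)-\frac1rH(a_1)\Big), \]
where the maximum is over all admissible tuples. It is attained by compactness, and $B(T)\le\log|A|$. We choose $D=D(\eps,r)\ge4$ so large that
\begin{equation}\label{eq:D}
\frac{2}{\eps\log D}\le\frac2r-1,
\end{equation}
and we write $L(T):=\log(C_0\sqrt T)$. We claim that
\begin{equation}\label{eq:B}
\beta(T):=B(T)-\frac{L(T)}{\eps}\le\frac{2D}{\eps}\qquad\text{for all even }T\ge D.
\end{equation}

Let us first deduce the lemma from \eqref{eq:B}. Suppose that $g\ne0$ has spectrum in $A$, put $c(a):=|\widehat g(a)|+|\widehat g(-a)|$, and let $T$ be the least even integer with $T\ge\max(s,D)$. Then
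\[ \|g\|_T^T\le\Sigma:=\sum_{a_1+\cdots+a_T=0}c(a_1)\cdots c(a_T). \]
The terms of this sum, divided by $\Sigma$, form the law of an admissible tuple. For this tuple, Jensen's inequality gives $H(a_1)+r\E\log c(a_1)\le r\log\|c\|_r$, and therefore
\[ \log\Sigma=H(a_1,\ldots,a_T)+T\,\E\log c(a_1)\le TB(T)+T\log\|c\|_r. \]
Thus $\|g\|_s\le 2e^{2D/\eps}(C_0\sqrt T)^{1/\eps}\|\widehat g\|_r$, as required.

It remains to prove \eqref{eq:B}. Take a tuple at which $B(T)$ is attained. A random permutation of its entries does not decrease its entropy, so we may assume that it is exchangeable. We put $H_t:=H(a_1,\ldots,a_t)$, $H_0:=0$, and
\[ h(t):=H(a_1,\ldots,a_t\mid a_{t+1},\ldots,a_T)=H_T-H_{T-t}. \]
By exchangeability, $h(t)-h(t-1)=H(a_1\mid a_{t+1},\ldots,a_T)$. These differences are nondecreasing in $t$ and lie in $[0,H_1]$, and hence the same is true of $\omega(t):=h(t)/t$. Once $a_{t+1},\ldots,a_T$ are given, the sum of the first $t$ entries is constant. Applying Lemma~\ref{lem:entropy} conditionally and averaging, we get, for $2\le t\le T$,
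\begin{align*}
\omega(t)&\le\Big(1-\frac\eps2\Big)\big(h(t)-h(t-1)\big)+L(T)\\
&\le\Big(1-\frac\eps2\Big)\omega(t)+(t-1)\big(\omega(t)-\omega(t-1)\big)+L(T).
\end{align*}
Let $j:=\lfloor T/D\rfloor$, so that $T/(2D)\le j\le T/D$. For $j<t\le T$, we have shown that
\[ \frac{\eps\,\omega(j)/2-L(T)}{t-1}\le\omega(t)-\omega(t-1). \]
Summing over these $t$ gives $\eps\,\omega(j)/2-L(T)\le H_1/\log D$. In view of \eqref{eq:D}, this yields
\begin{equation}\label{eq:hj}
h(j)\le\Big(\frac2r-1\Big)jH_1+\frac{2jL(T)}{\eps}.
\end{equation}

We now build a longer tuple. Let $Z:=a_1+\cdots+a_j$ and $\mathbf b:=(a_{j+1},\ldots,a_T)$, and let $\mathbf b'$ be a conditionally independent copy of $\mathbf b$ given $Z$. Then $(\mathbf b,-\mathbf b')$ is an admissible tuple of length $T':=2(T-j)$, and $T\le T'\le 2T$. The variable $Z$ is a function both of $(a_1,\ldots,a_j)$ and of $\mathbf b$. Its entropy is therefore at most their mutual information, which is $H_j-h(j)\le jH_1-h(j)$. Using \eqref{eq:hj}, we find that
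\[ H(\mathbf b,\mathbf b')=2H_{T-j}-H(Z)\ge2H_T-h(j)-jH_1
\ge 2H_T-\frac{2jH_1}{r}-\frac{2jL(T)}{\eps}. \]
Subtracting $T'H_1/r$, we obtain $T'B(T')\ge2TB(T)-2jL(T)/\eps$, or equivalently
\[ B(T')\ge B(T)+\frac{j}{T-j}\,\beta(T). \]
We also have $L(T')\le L(T)+1/2$. Hence $\beta(T)>2D/\eps$ would imply $\beta(T')\ge\beta(T)+1/(2\eps)$. By iteration, $\beta$ would then be unbounded above, which contradicts $\beta\le\log|A|$. This proves \eqref{eq:B}.
\end{proof}

\section{The resonators and their modulation}\label{sec:res}

We fix $q$ with $p<q<2$, and then $\eta>0$ such that
\begin{equation}\label{eq:eta}
\frac1{p_1}:=\frac1p-3\eta>\frac1q .
\end{equation}
In particular, $\eta<\eps/6$. In this section and the next, implied constants and the meaning of ``large'' depend only on $C_0$, $p$, $q$, and $\eta$.

Let $A\subset\Lambda$ be a finite set whose cardinality $N$ is large, and put
\[ k:=\lfloor N^{\eps-2\eta}\rfloor,\qquad s:=k\log N,\qquad \tau:=2\sqrt{\frac{\log N}{k}}. \]
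Thus $2<s\le N$. Let $a_1,a_2,\ldots$ be independent and uniformly distributed on $A$. We denote by $P_m$ the law of $X_m:=a_1+\cdots+a_m$, with $X_0:=0$, and by $S_m$ its support. Our resonators are
\[ R_m:=\sum_{n\in S_m}\sqrt{P_m(n)}\,e_n. \]

\begin{lemma}\label{lem:holder}
If $1\le m\le k$ and $g$ is a trigonometric polynomial with nonnegative coefficients, then
\[ \sum_{n,n'}\widehat g(n'-n)\sqrt{P_m(n)P_{m+1}(n')}\le 3\|g\|_s. \]
\end{lemma}

\begin{proof}
The sum equals $\int_G gR_m\overline{R_{m+1}}$. We have $\|R_m\|_2=\|R_{m+1}\|_2=1$, and $\|R_m\|_\infty\le N^{k/2}$ because $R_m$ has at most $N^k$ terms. If $1/s+1/s^*=1/2$, then
\[ \|R_m\|_{s^*}\le\|R_m\|_\infty^{2/s}\|R_m\|_2^{1-2/s}\le N^{k/s}<3, \]
and the result follows from H\"older's inequality.
\end{proof}

For $m\ge1$ and $n$ in $S_m$, we define a vector $\Phi_m(n)$ in $\R^A$ by
\[ \Phi_m(n)_a:=\sqrt{\Prob(a_1=a\mid X_m=n)}=\sqrt{\frac{P_{m-1}(n-a)}{NP_m(n)}}. \]
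It is a unit vector in the Euclidean norm $|\cdot|$. On $S_m\times S_{m+1}$, we consider the two functions
\[ v(n,n'):=\Phi_{m+1}(n')-\Phi_m(n),\qquad u(n,n'):=\log P_m(n)-\log P_{m+1}(n'). \]
For $n$ in $S_m$ and $a$ in $A$, the definitions give
\begin{equation}\label{eq:edge}
\sqrt{P_m(n)P_{m+1}(n+a)}=P_m(n)e^{-u(n,n+a)/2},\qquad
\Phi_{m+1}(n+a)_a=\frac{e^{u(n,n+a)/2}}{\sqrt N}.
\end{equation}
The next lemma provides a step of the walk at which $v$ is small and $u$ is large.

\begin{lemma}\label{lem:step}
There exist an integer $1\le m\le k$ and a number $u_0\ge\eta\log N$ such that
\[ \Prob\big(|v(X_m,X_{m+1})|\le\tau\ \text{ and }\ |u(X_m,X_{m+1})-u_0|\le1\big)\ge\frac1{2\log N}. \]
\end{lemma}

\begin{proof}
For probability vectors $\pi$ and $\pi'$, the bound $\log x\le x-1$, applied with $x=\sqrt{\pi'_a/\pi_a}$, shows that
\[ \sum_a\big(\sqrt{\pi_a}-\sqrt{\pi'_a}\big)^2\le\sum_a\pi_a\log\frac{\pi_a}{\pi'_a}. \]
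We take for $\pi$ and $\pi'$ the conditional laws of $a_1$ given respectively $X_m$ and $X_{m+1}$. Since $a_{m+1}$ is independent of $(a_1,X_m)$, the vector $\pi$ is also the law of $a_1$ given the pair $(X_m,X_{m+1})$. Hence
\[ \E\,|\Phi_{m+1}(X_{m+1})-\Phi_m(X_m)|^2\le\E\log\frac{\pi_{a_1}}{\pi'_{a_1}}
=H(a_1\mid X_{m+1})-H(a_1\mid X_m). \]
The sum of the right-hand side over $1\le m\le k$ is at most $\log N$. We choose $m$ in this range so that the left-hand side is at most $(\log N)/k=\tau^2/4$. Then $|v(X_m,X_{m+1})|\le\tau$ with probability at least $3/4$.

Now write $U:=u(X_m,X_{m+1})$. The second identity in \eqref{eq:edge} shows that $U\le\log N$. The first identity, Lemma~\ref{lem:holder}, and \eqref{eq:R} give
\[ \E\, e^{-U/2}\le\frac3N\Big\|\sum_{a\in A}e_a\Big\|_s\ll\sqrt s\,N^{-\eps/2}\le N^{-\eta}\sqrt{\log N}. \]
By Markov's inequality, $\Prob(U<\eta\log N)\ll N^{-\eta/2}\sqrt{\log N}$, and so this probability is less than $1/4$. With probability at least $1/2$, we therefore have both $|v(X_m,X_{m+1})|\le\tau$ and $\eta\log N\le U\le\log N$. We finish by covering the latter range by at most $\log N$ intervals $[u_0-1,u_0+1]$ with $u_0\ge\eta\log N$.
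\end{proof}

We keep these values of $m$ and $u_0$. For $f$ in $\PL$ and a function $\kappa$ on $S_m\times S_{m+1}$, we set
\[ J(\kappa):=\sum_{n\in S_m}\sum_{n'\in S_{m+1}}\widehat f(n'-n)\sqrt{P_m(n)P_{m+1}(n')}\,\kappa(n,n'). \]
Each of $u$ and $v$ is the difference between a function of $n$ and a function of $n'$. This allows us to insert smooth functions of $u$ and $v$ by changing only the phases in the resonators.

\begin{lemma}\label{lem:mod}
Let $\mu$ be a finite complex measure on $\R^A\times\R$, and put
\[ K(v,u):=\int e^{i(\xi\cdot v+\zeta u)}\,d\mu(\xi,\zeta). \]
If $y$ is in $G$ and $\kappa(n,n')=e_{n-n'}(y)K\big(v(n,n'),u(n,n')\big)$, then $|J(\kappa)|\le\|\mu\|\,\|f\|_\infty$.
\end{lemma}

\begin{proof}
It suffices to treat a unit point mass $\mu$. In that case $\kappa(n,n')=z(n)\overline{z'(n')}$, where $|z(n)|=|z'(n')|=1$. Then $J(\kappa)=\int_G fQ\overline{Q'}$ with
\[ Q:=\sum_n z(n)\sqrt{P_m(n)}\,e_n,\qquad Q':=\sum_{n'}z'(n')\sqrt{P_{m+1}(n')}\,e_{n'}. \]
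Both polynomials have norm $1$ in $L^2(G)$, so the Cauchy--Schwarz inequality gives the result.
\end{proof}

\section{Proof of Theorem~\ref{thm:rider}}\label{sec:proof1}

Let $f$ be in $\PL$ and $\lambda>0$. Suppose that $A\subset\Lambda$ has $N$ elements and that $\lambda\le|\widehat f(a)|\le2\lambda$ for all $a$ in $A$. We will show that there is an $N_0=N_0(C_0,p,q,\eta)\ge1$ such that
\begin{equation}\label{eq:level}
\lambda\le N^{-1/p_1}\|f\|_\infty+N^{-1}\|\widehat f\,\|_q\qquad\text{whenever }N\ge N_0.
\end{equation}

We apply the construction of Section~\ref{sec:res} to $A$. Choose unimodular numbers $c_a$ with $c_a\widehat f(a)=|\widehat f(a)|$. For $v$ in $\R^A$ and $u$ in $\R$, define
\[ g_v:=\sum_{a\in A}c_av_ae_a,\qquad w(v,u):=\exp\Big(-\frac{|v|^2}{\tau^2}-(u-u_0)^2\Big). \]
When these expressions occur in a function of $(n,n')$, it is understood that $v=v(n,n')$ and $u=u(n,n')$. We will estimate $J(\kappa_0)$ from below and from above, where
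\[ \kappa_0(n,n'):=w(v,u)\,\widehat{g_v}(n'-n). \]

We begin with the lower bound. The function $\kappa_0$ vanishes unless $n'=n+a$ with $a$ in $A$, and then \eqref{eq:edge} gives
\begin{equation}\label{eq:main}
J(\kappa_0)=\sum_{a\in A}|\widehat f(a)|\sum_{n\in S_m}P_m(n)\,w(v,u)\Big(\frac1{\sqrt N}-e^{-u/2}\Phi_m(n)_a\Big).
\end{equation}
The pair $(X_m,X_{m+1})$ equals $(n,n+a)$ with probability $P_m(n)/N$, and $w\ge e^{-2}$ on the event in Lemma~\ref{lem:step}. The first term in the parentheses therefore contributes at least $\lambda\sqrt N/(2e^2\log N)$ to \eqref{eq:main}. As for the second term, we have
\[ w(v,u)e^{-u/2}\le2e^{-u_0/2}\le2N^{-\eta/2}\qquad\text{and}\qquad\sum_{a\in A}\Phi_m(n)_a\le\sqrt N, \]
so that it contributes at most $4\lambda N^{(1-\eta)/2}$ in absolute value. Hence
\begin{equation}\label{eq:lower}
J(\kappa_0)\gg\frac{\lambda\sqrt N}{\log N}.
\end{equation}

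For the upper bound, we truncate $g_v$, much as in Blei's work on uniformizable sets \cite{B1}. Fix a smooth compactly supported function $\chi:\C\to\C$ with $\chi(z)=z$ for $|z|\le1$ and $|\chi(z)|\le|z|$ for all $z$. Set $M:=\tau N^{\eta}$ and
\[ \kappa_1(n,n'):=w(v,u)\int_G M\chi\Big(\frac{g_v(y)}{M}\Big)e_{n-n'}(y)\,dy. \]
By Fourier inversion, $\chi(z)=\int_{\C}e^{i\Real(\overline\zeta z)}\,d\nu(\zeta)$ for a fixed finite measure $\nu$. For each $y$, the map $v\mapsto g_v(y)$ is real linear. It follows that $v\mapsto M\chi(g_v(y)/M)$ is the Fourier transform of a measure on $\R^A$ of norm at most $M\|\nu\|$. The Gaussian $w$ is the Fourier transform of a measure of norm $1$. We apply Lemma~\ref{lem:mod} to the product of these two functions and integrate over $y$. This gives
\begin{equation}\label{eq:upper}
|J(\kappa_1)|\ll M\|f\|_\infty\ll N^{2\eta-\eps/2}\sqrt{\log N}\,\|f\|_\infty.
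\end{equation}

To compare $\kappa_0$ with $\kappa_1$, we set $t:=(2/\eta)(4+1/\eps)$. Lemma~\ref{lem:moments} with $1/r=(1+\eta)/2$, followed by H\"older's inequality, shows that $\|g_v\|_t\ll N^{\eta/2}|v|$ for every $v$ in $\R^A$. Consequently, for every pair $(n,n')$ in $S_m\times S_{m+1}$,
\begin{align*}
|\kappa_0(n,n')-\kappa_1(n,n')|&\le2w(v,u)\int_{|g_v|>M}|g_v(y)|\,dy\le2w(v,u)M^{1-t}\|g_v\|_t^t\\
&\ll MN^{-\eta t/2}\Big(\frac{|v|}{\tau}\Big)^te^{-|v|^2/\tau^2}\ll N^{-3-1/\eps},
\end{align*}
since $M\le N$. Let $f^*:=\sum_a|\widehat f(a)|e_a$, where the sum is over the whole spectrum of $f$. By Lemma~\ref{lem:holder}, Lemma~\ref{lem:moments} with $r=q$, and the bound $s\le N$,
\begin{equation}\label{eq:error}
|J(\kappa_0)-J(\kappa_1)|\ll N^{-3-1/\eps}\|f^*\|_s\ll N^{-3}\|\widehat f\,\|_q.
\end{equation}
We combine \eqref{eq:lower}, \eqref{eq:upper}, and \eqref{eq:error}. Since $(1+\eps)/2=1/p$, the result is
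\[ \lambda\ll N^{2\eta-1/p}(\log N)^{3/2}\|f\|_\infty+N^{-3}\|\widehat f\,\|_q. \]
By the definition \eqref{eq:eta} of $p_1$, this proves \eqref{eq:level}.

Now suppose that $\|\widehat f\,\|_q=1$. We must show that $\|f\|_\infty\gg1$, and we may assume that $\|f\|_\infty\le1/N_0$. For each integer power $\lambda$ of $2$, let $N_\lambda$ be the number of $a$ with $\lambda\le|\widehat f(a)|<2\lambda$. If $N_\lambda\ne0$, then $\lambda\le\|f\|_\infty$. Moreover,
\[ \lambda N_\lambda^{1/p_1}\le2. \]
Indeed, this follows from \eqref{eq:level} when $N_\lambda\ge N_0$, and from $\lambda\le1/N_0$ when $0<N_\lambda<N_0$. As $q>p_1$, we conclude that
\[ 1=\sum_a|\widehat f(a)|^q\le\sum_{\lambda\le\|f\|_\infty}(2\lambda)^q\Big(\frac2\lambda\Big)^{p_1}\ll\|f\|_\infty^{q-p_1}. \]
Thus $\Lambda$ is $q$-Sidon whenever $p<q<2$. For $q\ge2$, the assertion follows from Parseval's identity. \qed

\section{Proof of Theorem~\ref{thm:union} and the corollary}\label{sec:proof2}

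\begin{proof}[Proof of \eqref{eq:arith}]
Suppose that $0<\eps<\delta(\Lambda)$. Then $d(A)\ge|A|^{\eps}$ for all sufficiently large finite subsets $A$ of $\Lambda$, and so condition (ii) of Lemma~\ref{lem:RP} holds. Hence $\Lambda$ is $p$-Rider with $p=2/(1+\eps)$, and Theorem~\ref{thm:rider} gives $\sigma(\Lambda)\le2/(1+\eps)$. It follows that $\sigma(\Lambda)\le2/(1+\delta(\Lambda))$, an inequality that is trivial when $\delta(\Lambda)=0$.

Conversely, if $\Lambda$ is $q$-Sidon with $1\le q<2$, then it is $q$-Rider, and Lemma~\ref{lem:RP} gives $\delta(\Lambda)\ge2/q-1$. This bound also holds for $q=2$, and therefore $\sigma(\Lambda)\ge2/(1+\delta(\Lambda))$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:union}]
A finite subset of $\Lambda_1\cup\Lambda_2$ has at least half of its elements in one of the two sets. Since $d(A)$ increases with $A$, we get $\delta(\Lambda_1\cup\Lambda_2)=\min(\delta(\Lambda_1),\delta(\Lambda_2))$, and we apply \eqref{eq:arith}.
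\end{proof}

\begin{proof}[Proof of the corollary]
Let $\Lambda$ be the set in (a), and let $A$ be a finite subset of it. For one of the $\ell$ primes, the exponent of that prime takes at least $|A|^{1/\ell}$ different values on $A$. Integers for which these exponents are distinct form a quasi-independent set, as one sees by considering the term with the least exponent in a relation. Hence $\delta(\Lambda)\ge1/\ell$. On the other hand, the set $A=\Lambda\cap[1,x]$ has $|A|\asymp(\log x)^{\ell}$ for large $x$, while counting subset sums gives $2^{d(A)}\le|A|x+1$. Thus $d(A)\ll\log x$, so that $\delta(\Lambda)=1/\ell$, and (a) follows from \eqref{eq:arith}.

For (b), let $s\ge2\alpha$. The map $\widehat f\mapsto f$ has norm at most $C(s/\alpha)^{\alpha/2}$ from $\ell^2(\Lambda)$ to $L^{s/\alpha}(G)$, and norm at most $1$ from $\ell^1(\Lambda)$ to $L^\infty(G)$. The Riesz--Thorin theorem, with weight $1/\alpha$ on the first bound, gives \eqref{eq:R} with $\eps=1/\alpha$; the range $2\le s<2\alpha$ follows after increasing $C_0$. By Lemma~\ref{lem:RP}, $\Lambda$ is $2\alpha/(\alpha+1)$-Rider, and Theorem~\ref{thm:rider} applies.
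\end{proof}

\end{document}
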